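\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\AA{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\Gm{{\mathbb G}_m}
\def\cO{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\cM{\mathcal{M}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\reg{{\rm reg}}
\def\sing{{\rm sing}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{Arcs, monodromy and inversion of adjunction}
\author{Claude}
\date{Autonomous unpublished manuscript}
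\keywords{Arcs, minimal log discrepancies, inversion of adjunction,
local fundamental group, rational curves}
\maketitle

\section*{Introduction}

Inversion of Adjunction compares the singularities of a variety with those
of a divisor on it. Its precise form, an equality of minimal log
discrepancies, is now known to be false in general. We show that on a log
terminal variety the only obstruction to this equality is topological, and
we give the formula that replaces it.

Let $X$ be a normal $\QQ$-Gorenstein complex variety, and let
$Y=\sum_iq_i\cdot Y_i$, with $q_i\in\RR_{\geq0}$ and $Y_i$ proper closed
subschemes. Let $D$ be a normal prime Cartier divisor contained in no $Y_i$.
Koll\'ar and Shokurov conjectured that
\begin{equation}\label{pia}
\mld(W;X,D+Y)=\mld(W;D,Y\vert_D)
\end{equation}
for every nonempty proper closed subset $W\subset D$. Ein, Musta\c t\u a and
Yasuda \cite{EMY} proved this when $X$ is smooth, however singular $D$ may be.

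Suppose now that $X$ is log terminal, and let $x\in D$. Let $G$ be the
fundamental group of the smooth locus of a small neighbourhood of $x$ in $X$;
it is finite by \cite{Braun}. If $v=k\cdot\ord_E$, with $k$ a positive
integer and $E$ a divisor over $X$ or over $D$ with center $x$, then a loop
going $k$ times around $E$ defines a conjugacy class $[v]$ in $G$. For a
conjugacy class $c$ we define $\mld^c$ in the same way as $\mld$, using only
the $v$ with $[v]=c$. We say that $c$ \emph{occurs on $D$} if there is such a
$v$ over $D$. The trivial class always occurs.

\begin{theorem}\label{main0}
Let $X$ be log terminal, and let $Y$, $D$ and $x$ be as above. If the class
$c$ occurs on $D$, then
$$\mld^c(x;X,D+Y)=\mld^c(x;D,Y\vert_D).$$
Consequently
$$\mld(x;D,Y\vert_D)=\min_{c\ \text{\rm occurs on}\ D}\mld^c(x;X,D+Y),$$
and {\rm(\ref{pia})} holds at $x$ if and only if
$\min_c\mld^c(x;X,D+Y)$ is attained at a class that occurs on $D$.
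\end{theorem}

Nothing is assumed about the singularities of $(D,Y\vert_D)$ beyond the
normality of $D$. In particular, every log terminal singularity has a finite
cover, \'etale in codimension one, on which (\ref{pia}) holds at the given
point for all $D$ and $Y$. Part of the group $G$ is harmless as well. We call
$[v]$ a \emph{crepant class} if $v$ has log discrepancy $1$ with respect to
$X$ and its center contains $x$.

\begin{theorem}\label{simply0}
Let $X$ be log terminal, and suppose that at every point of $W$ the group $G$
is generated by crepant classes. Then {\rm(\ref{pia})} holds for all $D$ and
$Y$. This applies if the groups $G$ are trivial, and also if $X$ has a crepant
resolution.
\end{theorem}

The argument works for every log canonical place, not only for $D$ (see
Theorem~\ref{main}). This gives the case of higher codimension, and with it
ambient varieties that are not log terminal.

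\begin{theorem}\label{ci0}
Theorems~\ref{main0} and~\ref{simply0} remain true, with $D+Y$ replaced by
$D_1+\dots+D_r+Y$, if $D$ is a normal variety of codimension $r<\dim X$ which
is the scheme-theoretic intersection of Cartier divisors $D_1,\dots,D_r$. They
also remain true, with the same groups $G$, if $X$ is replaced by such a
normal complete intersection in $X$.
\end{theorem}

Ein and Musta\c t\u a \cite{EM} extended the theorem of \cite{EMY} to local
complete intersections. Nakamura and Shibata proved (\ref{pia}) for quotient
singularities when $D$ is log terminal \cite{NS1} and in dimension four
\cite{NS4}, and they found counterexamples with quotient singularities in all
dimensions at least five \cite{NS2}. Very recently, proofs of the lower
semicontinuity of minimal log discrepancies were announced by Landi
\cite{Landi} and Liu \cite{Liu}. Semicontinuity implies (\ref{pia}) when the
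pair is plt or dlt, or when $D$ is log terminal, by \cite{Liu} and \cite{GNS}.
We do not use these results. For more singular $D$, the closest work is
\cite{NS3}, where Nakamura and Shibata find the criterion in
Theorem~\ref{main0} for complete intersections in finite quotients of smooth
varieties. Theorems~\ref{main0} and~\ref{ci0} extend it from quotient
singularities to all log terminal singularities. We do not know whether
Theorem~\ref{main0} holds for every log canonical $X$.

The proof in \cite{EMY} moves a family of jets into $D$ by rescaling the
parameter. On a singular variety we use instead deformations of arcs in which
the point of contact with the singular locus may split into several points.
Such deformations bound log discrepancies, by a dimension count in a
finite-dimensional model of the kind introduced in \cite{GK} and \cite{Dr}.
To construct them we degenerate $X$ to a cone. There we use the rational
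curves in the smooth loci of Fano varieties found by Z.~Xu \cite{ZXu}, and
the grafting of spheres due to Donaldson \cite{Do} and Gournay \cite{Go}.

The paper is organized as follows. The first section states the general
theorem and deduces the above results. The second contains the dimension
count. In the third we construct rational curves on cones, and in the fourth
we compare arcs on $X$ with arcs on the cone. The last section proves the
general theorem.

\section{Log discrepancies and monodromy}

We work over $\CC$ and follow \cite{KM}. Log terminal varieties are
$\QQ$-Gorenstein, and $n=\dim X\geq2$. By a \emph{valuation} we mean
$v=k\cdot\ord_E$, with $k$ a positive integer and $E$ a divisor over $X$. Its
center is $c_X(v)$, and its log discrepancy is $a(v;X,Y)=k\cdot a(E;X,Y)$.
We let $\mld(W;X,Y)$ be the infimum of $a(v;X,Y)$ over the $v$ with
$c_X(v)\subseteq W$; it is nonnegative or $-\infty$.

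Let $X$ be log terminal, and let $x$ and $G$ be as in the Introduction. We
replace $X$ by an affine \'etale neighbourhood of $x$ on which $K_X$ is
torsion, and which has a Galois cover $\widetilde X\to X$ with group $G$,
\'etale over $X_\reg$, with a single point $\widetilde x$ over $x$. The smooth
locus of $\widetilde X$ is simply connected near $\widetilde x$. Hence the
index one cover splits there, and we may assume $K_{\widetilde X}\sim0$. Every
loop in $X_\reg$, and so every valuation $v$, has a \emph{monodromy}, which is
a conjugacy class $[v]$ in $G$.

We fix a normal subgroup $H\subseteq G$ generated by some set of crepant
classes, possibly empty. A \emph{sector} is a conjugacy class in $G/H$.

Let $B\subset X$ be a proper closed subset containing $X_\sing$ and the
subschemes under consideration. A \emph{log resolution} $\mu:X'\to X$ is the
blow-up of an ideal cosupported in $B$, with $X'$ smooth and
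$\mu^{-1}(B)=\bigcup_{i=1}^sE_i$ a simple normal crossing divisor. We require
that the exceptional locus and the inverse images of these subschemes are
divisors, and that all intersections of the $E_i$ are connected.

A \emph{type} is a vector $\nu\in\NN^s$ such that
$E_\nu:=\bigcap_{\nu_i>0}E_i$ is nonempty. We write $e_i$ for the basis
vectors. If $\fc\cO_{X'}$ is invertible, with cosupport in $\bigcup_iE_i$, we
put $\ord_\nu\fc=\sum_i\nu_i\ord_{E_i}\fc$. We also put
$$a(\nu)=\sum_i\nu_i\,a(E_i;X),\qquad a(\nu;Y)=\sum_i\nu_i\,a(E_i;X,Y).$$
Using a relatively ample divisor supported on $\bigcup_iE_i$, we find such
ideals $\fb$ and $\fb_i$ with $\fb_i\cO_{X'}=\fb\cO_{X'}(-E_i)$. Thus
\begin{equation}\label{coords}
\nu_i=\ord_\nu\fb_i-\ord_\nu\fb.
\end{equation}

An \emph{arc} is a germ of a holomorphic map $(\CC,0)\to X$ whose image is
not contained in $B$. The type of an arc or of a valuation is the vector of
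its orders along the $E_i$. The monodromy of an arc is that of the image of a
small circle.

\begin{lemma}\label{types}
The monodromy of an arc or of a valuation depends only on its type $\nu$; we
denote it by $[\nu]$. If $v$ has type $\nu$, then $a(v;X,Y)-a(\nu;Y)$ is a
nonnegative integer. Every type $\nu\neq0$ is the type of a valuation with
center $E_\nu$ on $X'$ for which this integer is zero.
\end{lemma}

\begin{proof}
Near a point of the connected set $E_\nu\setminus\bigcup_{\nu_i=0}E_i$, the
loops $g_i$ around the $E_i$ commute, and an arc of type $\nu$ gives the loop
$\prod_ig_i^{\nu_i}$. The valuation $k\cdot\ord_E$ has the type and the
monodromy of an arc meeting $E$ with multiplicity $k$ at a general point. The
difference in the statement is $a(v;X',\sum_iE_i)$, which vanishes for the
monomial valuation with weights $\nu$.
\end{proof}

We call a type $\nu$ \emph{neutral} if $a(\nu)=1$ and $[\nu]\subseteq H$. By
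the lemma, if $a(v;X)=1$ and $[v]\subseteq H$, then the type of $v$ is zero
or neutral. For example, $e_i$ is neutral if $E_i$ is not exceptional.

\begin{definition}
Let $F$ be one of the $E_i$. A sector \emph{meets $F$} if it is the sector of
a valuation whose center on $X$ is $x$ and whose center on $X'$ lies in $F$.
\end{definition}

Our general result, proved in Section~5, is the following.

\begin{theorem}\label{main}
Let $X$ be log terminal, and let $F$ be one of the divisors $E_i$ on a log
resolution $X'$, with $a(F;X,Y)=0$. Let $v$ be a valuation with
$x\in c_X(v)$ whose sector meets $F$. Then there is a valuation $v'$ in the
same sector such that
$$c_{X'}(v')\subseteq F,\qquad c_X(v')\subseteq c_X(v),\qquad
a(v';X,Y)\leq a(v;X,Y).$$
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{main0}, \ref{simply0} and \ref{ci0}]
We treat at once the case $D=D_1\cap\dots\cap D_r$, and put
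$Y^+=\sum_jD_j+Y$. Along $D_\reg$, the variety $X$ is smooth and $\sum_jD_j$
has simple normal crossings. Resolve $(X,Y^+)$, $x$ and $W$ by a morphism
that is an isomorphism at the generic point of $D$, and let $D'$ be the
strict transform of $D$. Let $F$ be the divisor obtained by blowing up $D'$,
so $F=D'$ if $r=1$. Then $a(F;X,Y^+)=0$, and a valuation whose center on a
higher model lies in $F$ has center in $D'$.

The components of the normal crossing divisor that contain $D'$ have log
discrepancy zero and trivial monodromy. The other components cut out a normal
crossing divisor on $D'$, with the same monodromies and, by adjunction, with
the same log discrepancies for $(D,Y\vert_D)$. Comparing monomial valuations
as in Lemma~\ref{types}, we see that the following two sets have the same
monodromy classes, and the same infimum of log discrepancies in each class:
\begin{itemize}
\item the valuations over $D$ with center in $W$;
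\item the valuations over $X$ with center in $W$, whose center on the
resolution lies in $D'$.
\end{itemize}
This gives the inequality ``$\leq$'' in all the statements. It also shows
that a class occurring on $D$ meets $F$: add a large multiple of $|G|$ to the
weights of the components containing $D'$. Theorem~\ref{main} with $H=1$ now
gives the reverse inequality in Theorem~\ref{main0}. For
Theorem~\ref{simply0}, given $v$ with center in $W$, we apply
Theorem~\ref{main} with $H=G$ at any point $x\in c_X(v)$.

Suppose that $X$ has a crepant resolution, and let $H$ be generated by all
crepant classes. Then $\widetilde X/H\to X$ induces an \'etale cover of a
neighbourhood of the fiber of this resolution over $x$. Such neighbourhoods
are simply connected by \cite{Ta}, so $H=G$.

Finally, let $X_1=D_1\cap\dots\cap D_r$ be normal, and let $D$ be a normal
Cartier divisor on $X_1$. Locally $D=X_1\cap D_{r+1}$, and we regard $Y$ as a
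combination of subschemes of $X$. A class $c$ that occurs on $D$ occurs on
$X_1$, by the above comparison on a resolution of $X_1$. Hence both
$\mld^c(x;X_1,D+Y)$ and $\mld^c(x;D,Y\vert_D)$ are equal to
$\mld^c(x;X,D_1+\dots+D_{r+1}+Y)$. The same argument applies to
Theorem~\ref{simply0}.
\end{proof}

\section{Log discrepancies and deformations of arcs}

In this section $X$ is a normal affine variety of dimension $n$, and
$B\supseteq X_\sing$ is a proper closed subset. We fix finitely many ideals
cosupported in $B$. When a log resolution is given, they include $\fb$ and
the $\fb_i$.

A \emph{disc} is a holomorphic map $f$ from a disc in $\CC$ to $X$, with image
not contained in $B$. Its \emph{contacts} are its germs at the points of
$f^{-1}(B)$. Its \emph{contact data} consist of these points, their images in
$X$, and the orders of the fixed ideals there. An arc $\gamma$ is a
\emph{limit} of discs $f_j$ if $f_j\to\gamma$ uniformly on a neighbourhood of
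$0$ in which $\gamma$ has no contact other than at $0$. In this case, for
$j\gg0$, the monodromy of $\gamma$ is a product of conjugates of the
monodromies of the contacts $\beta$ of $f_j$. Moreover, Rouch\'e's theorem
gives, for every ideal $\fc$,
\begin{equation}\label{semi}
\ord_\gamma\fc\geq\sum_\beta\ord_\beta\fc\qquad(j\gg0).
\end{equation}

A \emph{projection} is a finite morphism $\pi:X\to\AA^n$, together with a
nonzero polynomial $\delta$ on $\AA^n$ that vanishes on $\pi(B)$ and such that
$\pi$ is \'etale over $\{\delta\neq0\}$. We write $\delta$ also for
$\delta\circ\pi$. Using a general linear projection, we can arrange that
$\delta$ does not vanish at a given point of $X\setminus B$.

\begin{lemma}\label{local}
Let the arc $\gamma$ be a limit of discs $f_j$.
\begin{enumerate}
\item[(i)] There is $L$ such that every arc $\gamma'\equiv\gamma\pmod{t^L}$ is
a limit of discs with the same contact data as the $f_j$. For a fixed
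projection with $\ord_\gamma\delta<\infty$, the number $L$ depends only on
$\ord_\gamma\delta$.
\item[(ii)] Suppose that each contact of each $f_j$ is given as a limit of
discs. Then $\gamma$ is a limit of discs whose contact data are obtained from
those of some $f_j$ by replacing each contact with the contact data of one of
its approximating discs.
\item[(iii)] Let finitely many closed subsets of $X$ be given. There are a
holomorphic germ $\Psi:(\CC^2,0)\to X$ with $\Psi(0,\cdot)=\gamma$, and an
index $j$, such that for $y\neq0$ the contacts of $\Psi(y,\cdot)$ correspond
bijectively to those of $f_j$, with the same orders of the fixed ideals, and
with centers in the same given subsets.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a projection with $e:=\ord_\gamma\delta<\infty$. Let $c\geq1$ be such
that $\delta^c$ annihilates $\Omega_{X/\AA^n}$. Choose $\ell>c$ such that the
fixed ideals contain $\delta^{\ell-1}$, and put $\kappa=\ell+c$.

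For $p$ in a compact subset of $X$ with $\delta(p)\neq0$, and for small
$h\in\CC^n$, the function $\delta/\delta(p)$ is close to $1$ on the segment
from $\pi(p)$ to $\pi(p)+\delta(p)^\kappa h$. Lift this segment starting at
$p$, and let $\sigma(p,h)$ be the endpoint. For every regular function $g$ on
$X$, the form $\delta^cdg$ is a regular combination of the differentials of
the components of $\pi$. Hence $\sigma(p,h)-p=O(|\delta(p)|^\ell|h|)$ in an
affine embedding of $X$. By normality, $\sigma$ extends holomorphically across
$\delta=0$, and $\sigma(p,h)\equiv p\pmod{\delta^\ell}$. We obtain:
\begin{itemize}
\item[$(*)$] if $f$ is a disc and $h$ is small and holomorphic, then
$\sigma(f,h)$ is a lift of $\pi f+\delta(f)^\kappa h$, close to $f$, with the
same contact data as $f$.
\end{itemize}

For (i), take $L>\kappa e$ and $h=(\pi\gamma'-\pi\gamma)/\delta(\gamma)^\kappa$,
so that $h(0)=0$. Then $\sigma(\gamma,h)$ and $\gamma'$ lift the same arc and
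are congruent modulo $t^{ce+1}$. The ideal $I$ of the diagonal in
$X\times_{\AA^n}X$ satisfies $\delta^cI\subseteq I^2$, so its order along this
pair of arcs is at most $ce$ or infinite. Hence $\gamma'=\sigma(\gamma,h)$,
which is the limit of the $\sigma(f_j,h)$.

For (ii), fix $f=f_j$. Near each zero $t_i$ of $\delta(f)$, let $g_i$ be an
approximating disc very close to $f$; if $t_i$ is not a contact, take $g_i=f$.
Let $Q_i$ be the Weierstrass polynomial of $\delta(g_i)$. By Weierstrass
division and the Chinese remainder theorem, there is a small $n$-tuple $P$ of
polynomials of degree $<\kappa e$ with
$\pi f+P\equiv\pi g_i\pmod{Q_i^\kappa}$ for all $i$. By $(*)$, the map
$\pi f+P$ lifts near $t_i$ with the contact data of $g_i$. Elsewhere it has a
unique lift close to $f$, as $\pi$ is \'etale there. These lifts glue.

For (iii), put $L_0=\kappa e^2$. Let $\cM$ be the germ at the origin of the set
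of $(P,t_1,\dots,t_e)$, where $P$ is an $n$-tuple of polynomials of degree
$<L_0$, the map $\pi\gamma+P$ lifts to a disc $f_P$ close to $\gamma$, and the
$t_i$ are the zeros of $\delta(f_P)$. On a fixed annulus the lift always exists
and is holomorphic in $P$. It extends inside if and only if its negative
Laurent coefficients vanish. Hence $\cM$ is analytic, and $f_P$ is a
holomorphic family. The coincidences among the $t_i$ and the orders of the
fixed ideals at these points divide $\cM$ into finitely many \emph{strata},
each a difference of analytic sets. By Weierstrass division and $(*)$, each
$f_j$ with $j\gg0$ has the contact data of some $f_P$, with $P\to0$. Now (iii)
follows from the curve selection lemma, after refining the strata by the given
closed subsets.
\end{proof}

We will use (ii) freely, together with the following three remarks. An arc
centered at a smooth point is a limit of discs that avoid a given subset of
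codimension two and are transverse to a given divisor. An arc of type
$\nu'+\nu''$ is a limit of discs with two contacts, of types $\nu'$ and
$\nu''$: in coordinates on $X'$, replace $t^{\nu_i'+\nu_i''}$ by
$t^{\nu'_i}(t-s)^{\nu_i''}$. Finally, a germ $\psi:(\CC^2,0)\to X$ with image
not in $B$ lifts to $X'$ away from the origin. Hence each branch of
$\psi^{-1}(B)$ has a type $\nu$, such that a curve meeting this branch away
from the origin, with multiplicity $k$, gives a contact of type $k\nu$.

The next result says that contacts can be merged without increasing their total
log discrepancy.

\begin{proposition}\label{merge}
Let $X$ be log terminal, let $B=\{\delta=0\}$ for some projection, and fix a
log resolution. Fix a set of types $\nu$ with $a(\nu)=1$, and call them
auxiliary. Let $\gamma$ be a limit of discs that have contacts of types
$\nu^1,\dots,\nu^k$, with $k\geq1$, and otherwise only auxiliary contacts. Then
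$\gamma$ is a limit of discs having a contact $\beta$ such that:
\begin{enumerate}
\item[(i)] $\beta$ is a limit of discs that have contacts of types
$\nu^1,\dots,\nu^k$, and otherwise only auxiliary contacts;
\item[(ii)] every other contact is a limit of discs with only auxiliary
contacts;
\item[(iii)] the type $\nu'$ of $\beta$ satisfies
$a(\nu')\leq\sum_{j=1}^ka(\nu^j)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the space $\cM$ above, with $\ell$ large. The ramification divisor
$R=K_X-\pi^*K_{\AA^n}$ is $\QQ$-Cartier and supported in $B$. We claim that a
stratum whose discs have contacts of types $\lambda^1,\dots,\lambda^r$ has pure
dimension
\begin{equation}\label{dim}
nL_0-\ord_\gamma R+\sum_{j=1}^r\bigl(1-a(\lambda^j)\bigr).
\end{equation}

Along an arc of type $\lambda$, the Jacobian determinant of $\pi\mu$ has order
$$J(\lambda)=a(\lambda)+\ord_\lambda R-\textstyle\sum_i\lambda_i.$$
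Consider jets modulo $t^{\kappa e}$. The jets of type $\lambda$ on $X'$ form a
smooth locally closed set of codimension $\sum_i\lambda_i$. The differential
of the map induced by $\pi\mu$ on jets is multiplication by the Jacobian
matrix. Its kernel has dimension $J(\lambda)$. It consists of multiples of
$t^{\kappa e-J(\lambda)}$, so it is tangent to this set. Therefore the map
has constant rank on the set, and the image of every nonempty open subset has
codimension $a(\lambda)+\ord_\lambda R$.

For $r\leq e$ fixed distinct points, the map taking $P$ to the jets of
$\pi\gamma+P$ at these points is affine and surjective. By Rouch\'e's theorem,
$\sum_j\ord_{\lambda^j}R=\ord_\gamma R$. Letting the $r$ points vary, we see
that (\ref{dim}) is an upper bound. Conversely, start from a point of the
stratum. Move the $r$ points slightly, and move the germs on $X'$ at these
points slightly, keeping their types. By $(*)$, every nearby $P$ that has the
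resulting jets in $\AA^n$ gives a point of the stratum. This proves the claim.

By hypothesis there is a stratum $\cS$, with the origin in its closure, whose
types are $\nu^1,\dots,\nu^k$ and auxiliary ones. The locus in
$\overline\cS$ where the first $k$ contact points coincide contains the origin
and is defined by $k-1$ equations. Hence some stratum $\cS'$ with
$\dim\cS'\geq\dim\cS-(k-1)$ meets it arbitrarily close to the origin. The
corresponding discs satisfy (i) and (ii), where $\beta$ is the contact at the
common point.

The formula for $J(\lambda)$ shows that $a(\lambda)+\ord_\lambda R\in\ZZ$ for
every type $\lambda$. By (ii) and Rouch\'e's theorem, the type $\lambda$ of a
contact other than $\beta$ has $\ord_\lambda R\in\ZZ$. Hence $a(\lambda)$ is an
integer, which is positive as $X$ is log terminal. Now (\ref{dim}) gives
$$1-a(\nu')\geq\sum_{j=1}^k\bigl(1-a(\nu^j)\bigr)-(k-1),$$
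which is (iii).
\end{proof}

\section{Rational curves on cones}

A \emph{log terminal cone} is a log terminal variety
$C=\Spec\bigoplus_{j\geq0}A_j$ with $A_0=\CC$. A morphism $\Phi:\AA^2\to C$ is
\emph{homogeneous of degree $d$} if $\Phi(\xi p)=\xi^d\cdot\Phi(p)$ for
$\xi\in\Gm$. We use the standard facts on free rational curves from
\cite{Ko}, and the following theorem of Z.~Xu: \emph{the smooth locus of a log
terminal Fano variety contains a very free rational curve}. See
\cite[Theorem~1.1]{ZXu}, and also \cite[Lemma~5.2]{JLR} for the passage from
free to very free curves.

Fix $m\geq1$, and let $Q=\AA^2/\mu_m$, graded so that its ring is generated in
degree one. Put $V=\Proj\cO(C\times Q)$. The group $\Gm$ acts freely on
$C\times(Q\setminus0)$, and $M_0=(C_\reg\times(Q\setminus0))/\Gm$ is a smooth
open subset of $V$ with complement of codimension at least two.

\begin{lemma}\label{big}
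The open set $M\subseteq M_0$ covered by the very free rational curves in $M_0$
has complement of codimension at least two.
\end{lemma}

\begin{proof}
A quotient of $C\times Q$ by a finite subgroup of $\Gm$ is \'etale in
codimension one, hence log terminal. For a suitable subgroup it is an ordinary
cone over $V$. Thus $V$ is a log terminal Fano variety, by
\cite[Lemma~3.1]{Ko2}. General deformations of a free curve avoid any given
subset of codimension two, so $M\neq\emptyset$.

Let $\Delta$ be a prime divisor on $V$. By \cite{BCHM} we can run a
$(-\Delta)$-MMP on a small $\QQ$-factorialization of $V$. It ends with a
contraction of fiber type for which the transform of $\Delta$ is relatively
ample, and whose general fiber is a log terminal Fano variety. A free rational
curve in the smooth locus of that fiber is free in the total space. A general
deformation of it gives a free curve in $M_0$ that meets $M$ and has positive
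intersection with $\Delta$. Attaching a very free curve and smoothing, we get
a very free curve in $M_0$ that meets $\Delta$. Hence
$\Delta\cap M\neq\emptyset$.
\end{proof}

We need a Runge type theorem. The idea of grafting many small spheres is taken
from \cite{Do} and \cite{Go}; see \cite{Wu} and \cite{HW} for recent related
work on projective varieties. Since we have to stay inside an open set, we give
a complete proof.

\begin{proposition}\label{runge}
Let $N$ be a smooth variety, and let $M\subseteq N$ be an open subset covered
by very free rational curves contained in $M$. Let $K_1,\dots,K_r\subset\PP^1$
be disjoint closed discs with centers $p_i$, and let $\Sigma$ be the complement
of their interiors. Let $\varphi:\PP^1\to N$ be continuous, holomorphic near
the $K_i$, with $\varphi(\Sigma)\subseteq M$. Then for every $L$ there is a
morphism $f:\PP^1\to N$ with $f(\Sigma)\subseteq M$, which is arbitrarily close
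to $\varphi$ on the $K_i$ and has the same $L$-jets at the $p_i$.
\end{proposition}

\begin{proof}
In this proof $n=\dim M$, and $\mathbf e_1,\dots,\mathbf e_n$ is the standard
basis of $\CC^n$.

\emph{Step 1: charts.} The map taking a morphism $\PP^1\to M$ to its $1$-jet at
$0$ is a submersion at every very free curve. Hence every point of $M$ lies in
a convex coordinate chart $\Omega\subset\CC^n$ with holomorphic maps
$\beta_k:\Omega\times\PP^1\to M$, for $1\leq k\leq n$, such that
$$\beta_k(y,\zeta)=y+\zeta\mathbf e_k+O(\zeta^2).$$

\emph{Step 2: grafting.} Let $\Delta=\{|z|<r_2\}$ and $A=\{r_1<|z|<r_2\}$. Let
$g$ be a smooth map from $\Delta$ to a compact subset of $\Omega$, with
$\overline\partial g$ compactly supported in $\{|z|<r_1\}$. We construct
holomorphic maps $G_\epsilon(g):\Delta\to M$ that converge to $g$ uniformly on
$A$ as $\epsilon\to0$.

By the Cauchy--Pompeiu formula,
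$$g(z)=h(z)+\sum_k\mathbf e_k\int\frac{\rho_k(\xi)}{z-\xi}\,dA(\xi),$$
with $h$ holomorphic and $\rho_k$ smooth and compactly supported. Let the $z_j$
be the points of the lattices $\epsilon(\ZZ[\sqrt{-1}]+k/n)$, for
$1\leq k\leq n$, that lie in a fixed compact subset of $\{|z|<r_1\}$ containing
these supports. Let $k(j)$ be the index of the lattice containing $z_j$, and
let $B_j$ be the disc of radius $\epsilon/3n$ around $z_j$. Put
$$\zeta_j=\frac{\epsilon^2\rho_{k(j)}(z_j)}{z-z_j},\qquad
R=h+\sum_j\zeta_j\mathbf e_{k(j)},\qquad R_j=R-\zeta_j\mathbf e_{k(j)}.$$
These are Riemann sums for the integral. Hence $R-g\to0$ uniformly outside
$\bigcup_j\frac12B_j$, and $R_j-g\to0$ on $B_j$, uniformly in $j$.

Consider holomorphic maps $y_j:B_j\to\CC^n$ within a small fixed distance of
the $R_j$. On the annulus $B_j\setminus\frac12\overline B_j$ we have
$\zeta_j=O(\epsilon)$, so
$$N_j:=\beta_{k(j)}(y_j,\zeta_j)-y_j-\zeta_j\mathbf e_{k(j)}=O(\epsilon^2).$$
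Let $N_j=N_j^++N_j^-$ be the Laurent decomposition, with $N_j^-$ vanishing at
infinity. Then $N_j^+=O(\epsilon^2)$ on $B_j$, and
$N_j^-=O(\epsilon^3/|z-z_j|)$ outside $\frac12\overline B_j$. Since
$\sum_{i\neq j}|z-z_i|^{-1}=O(\epsilon^{-2})$ on $B_j$, the map
$$(y_j)_j\longmapsto\Bigl(R_j+\sum_{i\neq j}N_i^--N_j^+\Bigr)_j$$
takes values within $O(\epsilon)$ of $(R_j)_j$ in the supremum norm. By the
same estimates, its Lipschitz constant is $O(\epsilon)$. It therefore has a
fixed point. For this fixed point,
$\beta_{k(j)}(y_j,\zeta_j)=R+\sum_iN_i^-$ on the $j$th annulus. We define
$G_\epsilon(g)$ by the left side on $B_j$, and by the right side outside
$\bigcup_j\frac12\overline B_j$. On $A$ it equals $R+O(\epsilon)$, as required.

Now replace $g$ by $g+a$, with $a$ in a small ball of
$H^\infty(\Delta)^n\oplus\mathcal V$. Here $\mathcal V$ is a finite-dimensional
space of bounded smooth maps whose $\overline\partial$ is compactly supported
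in $\{|z|<r_1\}$. The estimates are uniform in $a$, and
$G_\epsilon(g+a)\vert_A$ is holomorphic in $a$.

\emph{Step 3: gluing.} Triangulate $\Sigma$ so that $\varphi$ maps the $j$th
closed triangle into a chart $\Omega_j$ as in Step~1. Let $K$ be the union of
the $K_i$ and of the edges. Its complement has finitely many components, so
Mergelyan's theorem for manifold-valued maps \cite[Theorem~1.4]{Fo2} applies:
$\varphi\vert_K$ is a uniform limit of maps holomorphic near $K$, with the same
$L$-jets at the $p_i$. Let $f_0$ be such a map, close to $\varphi$.

Identify each open triangle conformally with the unit disc. For $r_1<r_2<1$
close to $1$, let $A_j\subset\Delta_j$ be the copies of $A\subset\Delta$ in the
$j$th triangle, and let $U\subset\PP^1$ be the complement of all the discs
$\{|z|\leq r_1\}$. Then $f_0$ is holomorphic near $\overline U$, it maps
$\overline U\cap\Sigma$ into $M$, and $f_0(\overline A_j)\subset\Omega_j$. By
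convexity, there are smooth maps $g_j:\overline\Delta_j\to\Omega_j$ equal to
$f_0$ near $\overline A_j$.

The bundle $f_0^*T_N$ is trivial near $\overline U$, and the graph of $f_0$ has
a Stein neighbourhood. Hence there is a holomorphic map $F(z,\eta)$ to $N$, for
$z$ near $\overline U$ and $\eta\in\CC^n$ small, with $F(z,0)=f_0(z)$ and
$\partial_\eta F(z,0)$ invertible (see \cite[\S3.3]{Fo1}). We want to solve
\begin{equation}\label{glue}
F(z,\eta(z))-G_\epsilon(g_j+a_j)(z)=0\quad\text{on every }A_j.
\end{equation}
Here $\eta\in H^\infty(U)^n$ vanishes to order $L+1$ at the $p_i$, while
$a_j\in H^\infty(\Delta_j)^n$ for $j>1$ and
$a_1\in H^\infty(\Delta_1)^n\oplus\mathcal V$. We let $\mathcal V$ be spanned by
the $\chi(z)z^{-i}\mathbf e_k$ with $1\leq i\leq i_0$, where the cutoff $\chi$
is $0$ near the origin and $1$ near $\overline A_1$.

By Step~2, the left side of (\ref{glue}) converges to
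$(F(z,\eta)-g_j-a_j)_j$ uniformly on a ball, hence in $C^1$ on a smaller ball.
The limit vanishes at the origin, and its differential there is
$$(\eta,a)\longmapsto\bigl(\partial_\eta F(z,0)\,\eta-a_j\bigr)_j.$$
This is the \v Cech differential, for the cover by $U$ and the $\Delta_j$, of a
fixed vector bundle on $\PP^1$ twisted by $\cO(i_0)$. For $i_0\gg0$ its $H^1$
vanishes, so the corresponding Cousin problems are solvable. Solutions with
bounded data are bounded, because $a_j$ is holomorphic across $|z|=r_1$ and
$\eta$ is holomorphic across $|z|=r_2$. Thus the differential is surjective.
By Graves' theorem, (\ref{glue}) has solutions that tend to zero with
$\epsilon$. The maps $F(z,\eta(z))$ and $G_\epsilon(g_j+a_j)$ glue to the
required $f$.
\end{proof}

\begin{corollary}\label{homog}
Let $C$ be a log terminal cone. Let $\alpha_1,\dots,\alpha_r$ be arcs on $C$,
not contained in $C_\sing$, whose loops have conjugates with product $1$ in
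$\pi_1(C_\reg)$. For all $m$ and $L$ there are a homogeneous morphism
$\Phi:\AA^2\to C$, of positive degree divisible by $m$, and distinct lines
$\Lambda_1,\dots,\Lambda_r$ through the origin, such that:
\begin{enumerate}
\item[(i)] $\Phi$ maps the complement of these lines to $C_\reg$;
\item[(ii)] the restriction of $\Phi$ to some arc transverse to $\Lambda_i$ at
a nonzero point is congruent to $\alpha_i$ modulo $t^L$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\widehat M\subseteq C_\reg\times(Q\setminus0)$ be the inverse image of the
set $M$ in Lemma~\ref{big}. That lemma gives
$\pi_1(\widehat M)=\pi_1(C_\reg)\times\ZZ/m$. Choose an arc $q$ on
$Q\setminus0$ with nonconstant image in $\PP^1$. By $(*)$ in Section~2, we can
change $(\alpha_i,q)$ modulo $t^L$ so that its generic point lies in
$\widehat M$; we may take $L$ so large that its loop is unchanged. The
hypothesis then gives a continuous map $\PP^1\to C\times(Q\setminus0)$ that
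equals these arcs near small discs $K_i$ and sends the rest to $\widehat M$.

Let $N\to V$ be a resolution, isomorphic over $M$, such that $N\setminus M$ is
a divisor. Apply Proposition~\ref{runge} to the induced map to $N$, with jets
of large order. By Rouch\'e's theorem, the resulting morphism sends
$\PP^1\setminus\{p_1,\dots,p_r\}$ to $M$. Its composition with $N\to V$ is
nonconstant. It lifts to a map
$(\Phi,\Phi'):\AA^2\setminus0\to C\times(Q\setminus0)$, homogeneous of some
degree $d>0$. Since $\AA^2\setminus0$ is simply connected, $\Phi'$ lifts to a
homogeneous map to $\AA^2\setminus0$, of degree $d/m$. Hence $m$ divides $d$.
Let $\Lambda_i$ be the line corresponding to $p_i$. Then (i) is clear, and (ii)
follows from the equality of jets, since units have $d$th roots.
\end{proof}

\section{Degeneration to a cone}

Let $X$ be affine and log terminal. A \emph{plt blow-up} is a projective
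birational morphism $X_1\to X$ whose exceptional locus is a prime divisor $E$,
with $(X_1,E)$ plt and $-E$ ample. Put
$\fa_j=\{g\in\cO(X)\mid\ord_Eg\geq j\}$ and
$$\cX=\Spec\bigoplus_{j\in\ZZ}\fa_ju^{-j},\qquad C=\{u=0\}\subset\cX.$$
Then $\cX$ is flat over $\AA^1$, and $\cX\setminus C=X\times\Gm$. If the center
of $E$ is a point, then $C$ is a log terminal cone \cite[\S2.4]{LX}. In
general, cutting by hyperplanes shows that the general fiber of $C$ over the
center of $E$ is a log terminal cone.

We call an arc \emph{smoothable} if it is a limit of discs contained in
$X_\reg$.

\begin{lemma}\label{plt}
There is $d>0$ such that every arc whose lift to $X_1$ meets $E$ at a general
point, with multiplicity $d$, is smoothable.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{big} to the general fibers of $C$. Since $\CC$ is uncountable,
there is $d>0$ such that every point of an invariant dense open subset of $C$
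has the form $\Phi(0,1)$, with $\Phi:\AA^2\setminus0\to C_\reg$ homogeneous of
degree $d$. By generic smoothness of the evaluation map, we may assume that the
bundle $\cT$ on $\PP^1$ to which $\Phi^*T_C$ descends is globally generated. An
arc $\gamma$ as in the statement lifts to the arc $(\gamma,u=t^d)$ on $\cX$,
whose center is such a point $\Phi(0,1)$.

Let $S$ be the blow-up of the closed point of $\Spec\CC[[s,t]]$, with
exceptional curve $R$, and let $\Lambda$ be the strict transform of $\{s=0\}$.
Consider the affine $S$-scheme
$$\cX_S=\Spec_S\textstyle\sum_j\fa_j\cdot\cO_S(jdR).$$
Where $R$ has a local equation $r$, this is the pull-back of $\cX$ by $u=r^d$.
Over $S\setminus R$ its fiber is $X$. Together, $\Phi$ and $\gamma$ define a
section over $R+\Lambda$, contained in the smooth locus of $\cX_S\to S$. For
$k\geq1$, the obstruction to extending a section from $kR+\Lambda$ to
$(k+1)R+\Lambda$ lies in $H^1(\PP^1,\cT(k-1))=0$.

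By the theorem on formal functions we obtain a homomorphism
$\cO(X)\to\CC[[s,t]]$ taking $\fa_j$ into $(s,t)^{jd}$, that is, a section over
$S$. It lies in the smooth locus, since it does so at the closed points of $S$.
Thus the homomorphism restricts to $\gamma$ for $s=0$, and the ideal of
$X_\sing$ generates an ideal of finite colength. By Artin approximation
\cite{Ar} there is a convergent homomorphism, congruent to it to arbitrarily
high order, which therefore has the second property too. Its restriction to
$s=0$ is smoothable, and so is $\gamma$, by Lemma~\ref{local}(i).
\end{proof}

\begin{proposition}\label{torsion}
Let $X$ be affine and log terminal, and fix a log resolution. There is $m>0$
such that every arc whose type is divisible by $m$ is smoothable.
\end{proposition}

\begin{proof}
On $X'$ we can split a contact, and then move its pieces to general points of
the $E_i$. Hence it is enough to find, for each exceptional $E_i$, some $m_i$
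such that the arcs of type $m_ie_i$ centered at general points of $E_i$ are
smoothable.

Let $\Delta$ be the reduced exceptional divisor. Over $X$, the divisor
$K_{X'}+\Delta$ is equivalent to an effective divisor with support $\Delta$. By
\cite{BCHM}, there is a $(K_{X'}+\Delta)$-MMP over $X$, through
$\QQ$-factorial dlt pairs, that contracts all components of $\Delta$. We argue
by descending induction on the order in which they are contracted. Let
$X_1\to X_2$ be the step that contracts $E_i$. Let the $E_k$ be the components
that survive it, and let $m'$ be a common multiple of their numbers $m_k$.

Take an affine open subset $U\subset X_2$ that meets the center of $E_i$, on
which $rE_k={\rm div}(g_k)$ for some $r>0$. Adjoining $(rm')$th roots of the
$g_k$ and normalizing gives a Galois cover $\widehat U\to U$. In codimension
one it is ramified only along the $E_k$, with index $m'$. Let
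$\widehat X_1\to\widehat U$ be the corresponding normalized cover of the part
of $X_1$ over $U$. The pair $(X_1,E_i+(1-1/m')\sum_kE_k)$ is plt. Hence
$\widehat X_1$, with the reduced inverse image of $E_i$, is plt, and likewise
$\widehat U$ is log terminal. The components of this inverse image are
disjoint, and so are their images, by connectedness of the fibers. After
shrinking $\widehat U$, we get a plt blow-up.

For suitable $m_i$, an arc of type $m_ie_i$ through a general point of $E_i$
lifts to an arc as in Lemma~\ref{plt}. The lift is a limit of discs in
$\widehat U_\reg$, which we may put in general position. The contacts of their
images with $X_\sing$ have types $m'e_k$ and are centered at general points of
the $E_k$. These are smoothable by induction.
\end{proof}

\smallskip

We return to the setting of Section~1, with a fixed log resolution and
$x\in B$. Choose $m\geq2$ as in Proposition~\ref{torsion} and divisible by
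$|G|$. By \cite[Lemma~1]{CXu} there is a plt blow-up with center $x$. Let $Z$
be the pull-back of the corresponding family $\cX$ by $u=w^m$, with its
morphism $\rho:Z\to X$. Then $\{w=0\}$ is the cone $C$, and
$Z\setminus C=X\times\Gm$. Since $C$ is a normal principal divisor, $Z$ is
normal and $K_Z$ is torsion. By \cite[Theorem~5.50]{KM}, the pair $(Z,C)$ is
plt.

The action $\xi*(p,w)=(p,\xi^{-1}w)$ of $\Gm$ extends to $Z$. It preserves
$\rho$, and on $C$ it is the $m$th power of the cone action. The ring $\cO(Z)$
is generated by $w$, of weight $-1$, and by elements of nonnegative weight.

We consider arcs and contacts on $Z$ with respect to the invariant subset
$$B_Z=\overline{B\times\Gm}\cup C_\sing.$$
It does not contain $C$, so there are arcs lying in $C$. The type of a contact
centered off $C$ is the type of its image in $X$. It is determined by the
contact data, if we take as fixed ideals those induced by $\fb$ and the
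$\fb_i$, saturated with respect to $w$.

\begin{definition}
An arc on $X$ \emph{reduces to} the type $\nu\neq0$ if it is a limit of discs
that have one contact of type $\nu$ and otherwise only neutral contacts. It
\emph{reduces to $0$} if it is a limit of discs with only neutral contacts. For
arcs on $Z$ we make the same definitions, requiring also that all the contacts
of the discs are centered off $C$.
\end{definition}

\begin{lemma}\label{red}
An arc centered at a smooth point of $Z$ reduces to $0$. If an arc $\alpha$ on
$Z$ reduces to $\nu$, then so do:
\begin{enumerate}
\item[(i)] its reparametrizations, and the arcs $\xi(t)*\alpha$ with $\xi$ a
unit;
\item[(ii)] the arcs congruent to $\alpha$ to sufficiently high order;
\item[(iii)] the arc $\rho\alpha$ on $X$, if it is not contained in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows by general position. Part (i) is clear, and (ii)
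is Lemma~\ref{local}(i). In (iii), the image of an approximating disc has
additional contacts where the disc meets $C\setminus B_Z$, and we may move these
to general points of $C$. There $\cX\dashrightarrow X'$ is a morphism, and each
$E_i$ pulls back to a multiple of ${\rm div}(u)={\rm div}(w^m)$. Hence these
contacts have types divisible by $m$, and they are smoothable.
\end{proof}

We show next that every type can be moved into the cone.

\begin{proposition}\label{tocone}
Let $\nu\neq0$ be a type with $x\in\mu(E_\nu)$. There is an arc $\alpha_\nu$,
lying in $C$, which is a limit of discs in $Z$ that have one contact of type
$\nu$ centered off $C$, and otherwise lie in $Z_\reg$. In particular,
$\alpha_\nu$ reduces to $\nu$.
\end{proposition}

\begin{proof}
Choose a projection $(\pi,\delta_0)$ for $(Z,B_Z)$ such that $\delta_0$ does
not vanish identically on $C$. Choose a multiple $\delta$ of $\delta_0$ that
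does. Fix a log resolution $Z'$ of $Z$ for the set $\{\delta=0\}$, such that
$Z'\to X'$ is a morphism. Let $m'$ be given for $Z'$ by
Proposition~\ref{torsion}.

At a point of $E_\nu\cap\mu^{-1}(x)$, take local coordinates that include
equations of the $E_i$ through this point. Number them so that $\nu$ becomes a
vector $(\nu_1,\dots,\nu_n)$, padded with zeros. For general constants $b_i$
put
$$\Theta(y,z)=\bigl(\mu(b_1y^cz^{\nu_1},\dots,b_ny^cz^{\nu_n}),\ w=y\bigr).$$
The ideal of $x$ pulls back into $(y^c)$. Hence for $c\gg0$ this is a
holomorphic germ $(\CC^2,0)\to Z$, and its image is not contained in
$\{\delta=0\}$. The branch $\{z=0\}$ has some type $\widetilde\nu$ on $Z'$.
Arcs of type $\widetilde\nu$ are centered off $C$ and have type $\nu$ on $X'$.

Let $k$ be a large multiple of $m'$. The arc $\Theta(t^k,t)$ is the limit of
the discs $\Theta((t-s)^k,t)$ as $s\to0$. These have a contact of type
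$\widetilde\nu$ at $t=0$ and a smoothable contact at $t=s$, and they otherwise
lie in $Z_\reg$. Hence $\Theta(t^k,t)$ is a limit of discs that have one
contact of type $\widetilde\nu$, and otherwise meet $\{\delta=0\}$
transversally at general points. By Rouch\'e's theorem, exactly $k$ of these
points lie on $C$.

Merge these $k$ contacts with the first one, using Proposition~\ref{merge} on
$Z$. We get an arc $\beta$ which is a limit of discs as in the statement. By
(\ref{semi}), $\ord_\beta w\geq k$, and the type $\nu'$ of $\beta$ on $Z'$
satisfies $a(\nu')\leq a(\widetilde\nu)+k$. Therefore
$a(\nu';C)\leq a(\widetilde\nu)$. As $(Z,C)$ is plt, all entries of $\nu'$
other than the one corresponding to $C$ are bounded independently of $k$. So
is $\ord_\beta\delta_0$.

Hence the number $L$ of Lemma~\ref{local}(i), for $\beta$ and
$(\pi,\delta_0)$, can be chosen independent of $k$. Modulo $t^k$ the arc
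$\beta$ lies in $C$. By Greenberg's theorem \cite{Gr} for the ring of
convergent power series, if $k\gg0$ there is an arc $\alpha_\nu$ in $C$ with
$\alpha_\nu\equiv\beta\pmod{t^L}$. We conclude by Lemma~\ref{local}(i).
\end{proof}

It remains to compare fundamental groups. Let $\widetilde Z$ be the
normalization of $Z$ in $\widetilde X\times\Gm$, and let $\widetilde C$ be the
inverse image of $C$. Since $|G|$ divides $m$, the morphism
$\widetilde Z\to Z$ is \'etale in codimension one. Hence
$(\widetilde Z,\widetilde C)$ is plt, and $\widetilde C$ is normal. The closure
of $\{x\}\times\Gm$ passes through the vertex of $C$, so the closure of
$\{\widetilde x\}\times\Gm$ contains a $G$-fixed point over the vertex. Thus
$\widetilde C$ is connected, and it is a log terminal cone. It is Gorenstein,
since $K_{\widetilde X}\sim0$ and $\widetilde C$ is principal.

The cover $\widetilde C\to C$ gives a surjection
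$\Gamma:=\pi_1(C_\reg)\to G$ with kernel $\pi_1(\widetilde C_\reg)$, and
$\Gamma$ is finite by \cite{Braun}. If an arc in $C$ reduces to $\nu$, then its
loop maps to the sector of $\nu$.

\begin{proposition}\label{kernel}
The kernel of $\Gamma\to G/H$ is generated, as a normal subgroup, by loops of
arcs in $C$ that reduce to $0$.
\end{proposition}

\begin{proof}
The group $H$ is generated by classes $[\nu]$, with $\nu$ neutral and
$x\in\mu(E_\nu)$. The corresponding arcs $\alpha_\nu$ reduce to $0$. It
therefore remains to generate $\pi_1(\widetilde C_\reg)$.

Outside a subset of codimension at least three, a Gorenstein log terminal
variety is locally the product of a smooth germ and of a surface that is smooth
or has a Du Val singularity \cite[Corollary~1.14]{Re}. Let $S_0$ be a general
transverse slice to a component of $\widetilde C_\sing$ of codimension two. Its
minimal resolution is simply connected. Hence the local fundamental group of
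$S_0$ is normally generated by the loops of general arcs transverse to the
exceptional curves. We call these \emph{Du Val arcs}.

\emph{The images in $C$ of Du Val arcs reduce to $0$.} We realize $S_0$ as a
fiber of a flat map from a germ of $\widetilde Z$ to $\CC^{n-1}$, given by $w$
and $n-2$ other regular functions. There is a subset $T\subset\widetilde X$ of
codimension at least three whose complement has a crepant resolution. The image
of $T\times\Gm$ in $\CC^{n-1}$ is not dense. Over a general line through the
base point, the family has a simultaneous resolution after a finite base change
\cite[Theorem~4.28]{KM}. Hence a Du Val arc is a limit of discs in the nearby
fibers, which lie in $(\widetilde X\setminus T)\times\Gm$. Lift their contacts
to the crepant resolution and put them in general position. They become
transverse, at general points, to divisors of log discrepancy $1$ over
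$\widetilde X$. Such a divisor restricts to a valuation $v$ over $X$ with
$a(v;X)=1$ and $[v]=1$. So the resulting contacts on $X$ are neutral.

\emph{The loops of Du Val arcs normally generate $\pi_1(\widetilde C_\reg)$.}
The quotient by these loops corresponds to a finite cover
$C'\to\widetilde C$, with $C'$ normal and connected. It is \'etale outside an
invariant closed subset $T'\subset\widetilde C$ of codimension at least three.
We must show that its degree is one. After replacing $w$ by a root of $w$,
which does not change $\widetilde C$, we may assume that the $\Gm$-action lifts
to $C'$.

Write $\cO(\widetilde Z)=\bigoplus_jI_jw^{-j}$. The ideals
$I_j\subseteq\cO(\widetilde X)$ are cofinal with the powers of the ideal of
$\widetilde x$. Let $\widehat\cO$ be the completed local ring at
$\widetilde x$, and put $A=\bigoplus_jI_j\widehat\cO\,w^{-j}$. The \'etale
cover of $\widetilde C\setminus T'$ extends uniquely, hence equivariantly, to
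$\{w^k=0\}\setminus T'$ for every $k$. Let $A'_k$ be the graded ring of
functions on the extended cover. The variety $C'$ is log terminal, hence
Cohen--Macaulay. So after removing the inverse image of $T'$, we still have
$H^0(\cO)=\cO(C')$ and $H^1(\cO)=0$. This gives exact sequences
$$0\longrightarrow\cO(C')\xrightarrow{\ w^k\ }A'_{k+1}\longrightarrow
A'_k\longrightarrow0.$$
Let $A'$ be the inverse limit, taken in each degree. Then $w$ is not a zero
divisor on $A'$, and $A'/w^kA'=A'_k$. As $\cO(C')$ is a domain, so is $A'$. By
completeness, lifts of homogeneous generators of $\cO(C')$ over
$\cO(\widetilde C)$ generate $A'$ as an $A$-module.

The finite morphism $\Spec A'\to\Spec A$ is \'etale over
$\widetilde C\setminus T'$, and it has the same degree as
$C'\to\widetilde C$. A branch divisor would be $\Gm$-invariant, so it would
pass through the vertex and meet $\widetilde C$ in codimension one. This is
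impossible. Inverting $w$ and taking degree zero, we get a domain, finite over
$\widehat\cO$ and \'etale in codimension one. By purity, its normalization is a
connected \'etale cover of the regular locus of $\Spec\widehat\cO$, of the same
degree. By Popescu's theorem \cite{Po}, this cover descends to the regular
locus of the henselization of $\widetilde X\times\AA^l$ at $(\widetilde x,0)$,
for some $l$. It is trivial there, since $\widetilde X_\reg$ is simply
connected near $\widetilde x$. Hence the degree is one.
\end{proof}

\section{Inversion of Adjunction}

We now put the pieces together. The aim is to construct a single arc on $X$
that deforms to a disc with one contact of the type of $v$, and with so many
contacts along $F$ that merging them forces the center into $F$.

\begin{proof}[Proof of Theorem~\ref{main}]
Write $e_F$ for the basis vector corresponding to $F$. By hypothesis there is a
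type $\lambda$ in the sector of $v$ with $\lambda_F>0$ and
$x\in\mu(E_\lambda)$. This persists on any higher log resolution. Indeed, for
$j$ a large multiple of $|G|$, the monomial valuation with weights
$\lambda+je_F$ has the same monodromy and has center $\mu(E_\lambda)$ on $X$.
Divided by $j$ it tends to $\ord_F$, so by (\ref{coords}) its center on the
higher model lies in the strict transform of $F$. The conclusion of the theorem
on a higher model implies it on the original one.

We may therefore assume that $B=\{\delta=0\}$ for a projection, and that the
ideal of $W=c_X(v)$ is among those resolved. Let $\nu\neq0$ be the type of $v$.
We use $m$, $Z$ and $C$ from Section~4. Fix $k>\ord_\lambda\fb$, and put
$$\tau=(m-1)\lambda+mk\,e_F.$$
Since $|G|$ divides $m$, the sector of $\tau$ is inverse to that of $\nu$.

\emph{Step 1: an arc on the cone.} Consider the arcs $\alpha_1=\alpha_\nu$ and
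$\alpha_2=\alpha_\tau$ of Proposition~\ref{tocone}. Their loops have conjugates
whose product lies in the kernel of $\Gamma\to G/H$. As $\Gamma$ is finite,
Proposition~\ref{kernel} gives arcs $\alpha_3,\dots,\alpha_r$ in $C$ that
reduce to $0$, such that Corollary~\ref{homog} applies to
$\alpha_1,\dots,\alpha_r$. We apply it with $L\gg0$, and get $\Phi$ of degree
$d=md'$. Choose coordinates $(p,q)$ on $\AA^2$ such that
$\Lambda_1=\{p=0\}$ and $\Lambda_2=\{q=0\}$.

The restrictions of $\Phi$ to two arcs transverse to $\Lambda_i$ at nonzero
points differ by a reparametrization and by the action of a unit. By
Lemma~\ref{red}, they reduce to $\nu$ if $i=1$, and to $0$ if $i\geq3$.
Similarly, by Lemma~\ref{local}(i), the arc $\alpha(t)=\Phi(1,t)$ has the
property of $\alpha_\tau$ in Proposition~\ref{tocone}. By
Lemma~\ref{local}(iii) and a translation of the second variable, there is a
germ $\Psi:(\CC^2,0)\to Z$ with the following properties:
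\begin{itemize}
\item $\Psi(0,z)=\alpha(z)$, and $\Psi(y,z)\in Z_\reg$ for $z\neq0$;
\item for $y\neq0$, the contact of $\Psi(y,\cdot)$ at $z=0$ is centered off $C$
and has type $\tau$.
\end{itemize}
The arc $\alpha(t^m)$ is the limit of the discs $\Psi(y,t^m)$, whose contact at
$t=0$ has type $m\tau$ and is smoothable. Hence $\alpha(t^m)$ reduces to $0$.

We claim that the arc
$$\omega(t)=\Phi(t,t^m)=t^{d'}*\alpha(t^{m-1})$$
reduces to $\nu$. It is the limit of the discs $\Phi(t,(t-s)^m)$ as $s\to0$.
For small $s\neq0$ and small $t$, the curve $(t,(t-s)^m)$ avoids the origin and
meets each $\Lambda_i$ with $i\neq2$ once, transversally. It meets $\Lambda_2$
only at $t=s$. The germ of the disc there is $\alpha(t^m)$, up to a
reparametrization and the action of a unit. Everywhere else the disc lies in
$Z_\reg$. Thus its germ at $t=0$ reduces to $\nu$, and all its other germs
reduce to $0$. The claim follows from Lemma~\ref{local}(ii).

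\emph{Step 2: an arc on $X$.} Put $\psi=\rho\Psi$. For every unit $\xi(t)$ and
every $b>d'$ we have
$$t^{d'}*\Psi(\xi t^b,t^{m-1})\equiv\omega(t)\pmod{t^{b-d'}},$$
because the generators of $\cO(Z)$ have weight at least $-1$. Fix $b\gg0$. By
Lemma~\ref{red}, every arc $\psi(\xi t^b,t^{m-1})$ that is not contained in $B$
reduces to $\nu$.

For $N\gg0$, the germ
$$\gamma(t)=\psi(t^b,t^{m-1+mN})$$
is not contained in $B$. It is the limit of the discs
$\psi(t^b,t^{m-1}(t-s)^{mN})$. Their germ at $t=0$ has the above form after a
reparametrization, so it reduces to $\nu$. Their contact at $t=s$ has type
$$mN\tau=mN(m-1)\lambda+Ke_F,\qquad K=m^2kN.$$
We split it into a smoothable contact and $K$ contacts of type $e_F$. All their
other contacts lift to arcs centered in $Z_\reg$, so they reduce to $0$.
Therefore $\gamma$ is a limit of discs with one contact of type $\nu$, with $K$
contacts of type $e_F$, and otherwise only neutral contacts. Since the type
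$mN\tau$ is itself divisible by $m$, the arc $\gamma$ also reduces to $\nu$. In
particular it lies in the sector of $\nu$.

We have $\psi^*\fb=z^{\ord_\tau\fb}\cdot J$, where the ideal $J$ does not
vanish identically on $\{z=0\}$. The order of $J$ along $(t^b,t^{m-1+mN})$
stays bounded as $N\to\infty$. Hence
\begin{equation}\label{upper}
\ord_\gamma\fb=K\ord_F\fb+mN(m-1)\ord_\lambda\fb+O(1).
\end{equation}

\emph{Step 3: merging.} Apply Proposition~\ref{merge} to $\gamma$ and to the
$K+1$ types $\nu,e_F,\dots,e_F$, with the neutral types as auxiliary ones. We
get an arc $\beta$, of some type $\nu'$. By part (ii) of that proposition,
$\nu'$ lies in the sector of $\gamma$, which is that of $v$. By parts (i) and
(iii), and by (\ref{semi}),
\begin{gather*}
a(\nu')\leq a(\nu)+K\,a(F;X),\\
\ord_\nu\fc+K\ord_F\fc\leq\ord_{\nu'}\fc\leq\ord_\gamma\fc,
\end{gather*}
for every ideal $\fc$ cosupported in $B$ that becomes invertible on $X'$.

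Taking for $\fc$ the ideals of the $Y_i$, and using $q_i\geq0$, we get
$$a(\nu';Y)\leq a(\nu;Y)+K\,a(F;X,Y)=a(\nu;Y)\leq a(v;X,Y).$$
Taking the ideal of $W$, we get $\mu(E_{\nu'})\subseteq W$. Finally, let
$\fb_F$ be the ideal $\fb_i$ corresponding to $F$. By (\ref{coords}) and
(\ref{upper}),
\begin{align*}
\nu'_F=\ord_{\nu'}\fb_F-\ord_{\nu'}\fb
&\geq K(\ord_F\fb+1)-\ord_\gamma\fb\\
&=mN\bigl(mk-(m-1)\ord_\lambda\fb\bigr)-O(1).
\end{align*}
This is positive for $N\gg0$, by the choice of $k$. The monomial valuation $v'$
with weights $\nu'$ therefore has all the required properties.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[Ar]{Ar} M.~Artin, \emph{On the solutions of analytic equations},
Invent. Math. \textbf{5} (1968).

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan,
\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. \textbf{23} (2010).

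\bibitem[Br]{Braun} L.~Braun, \emph{The local fundamental group of a Kawamata
log terminal singularity is finite}, Invent. Math. \textbf{226} (2021).

\bibitem[Do]{Do} S.~Donaldson, \emph{The approximation of instantons},
Geom. Funct. Anal. \textbf{3} (1993).

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc
theorem}, arXiv:math/0203263.

\bibitem[EM]{EM} L.~Ein and M.~Musta\c t\u a, \emph{Inversion of adjunction for
local complete intersection varieties}, Amer. J. Math. \textbf{126} (2004).

\bibitem[EMY]{EMY} L.~Ein, M.~Musta\c t\u a and T.~Yasuda, \emph{Jet schemes,
log discrepancies and inversion of adjunction}, Invent. Math. \textbf{153}
(2003).

\bibitem[Fo1]{Fo1} F.~Forstneri\v c, \emph{Stein manifolds and holomorphic
mappings}, second edition, Springer, 2017.

\bibitem[Fo2]{Fo2} F.~Forstneri\v c, \emph{Mergelyan's and Arakelian's theorems
for manifold-valued maps}, Mosc. Math. J. \textbf{19} (2019).

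\bibitem[GNS]{GNS} Y.~Gongyo, Y.~Nakamura and K.~Shibata, \emph{Lower
semi-continuity of minimal log discrepancies implies precise inversion of
adjunction for dlt pairs}, arXiv:2612.20564.

\bibitem[Go]{Go} A.~Gournay, \emph{A Runge approximation theorem for
pseudo-holomorphic maps}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem[Gr]{Gr} M.~Greenberg, \emph{Rational points in Henselian discrete
valuation rings}, Publ. Math. IH\'ES \textbf{31} (1966).

\bibitem[GK]{GK} M.~Grinberg and D.~Kazhdan, \emph{Versal deformations of
formal arcs}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[HW]{HW} W.~Hu and P.~Wu, \emph{One-cycles on rationally connected
varieties}, arXiv:2612.01264.

\bibitem[JLR]{JLR} E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Finding large
families of rational curves through Bend-and-Break}, arXiv:2608.27696.

\bibitem[Ko1]{Ko} J.~Koll\'ar, \emph{Rational curves on algebraic varieties},
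Springer, 1996.

\bibitem[Ko2]{Ko2} J.~Koll\'ar, \emph{Singularities of the minimal model
program}, Cambridge University Press, 2013.

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of
algebraic varieties}, Cambridge University Press, 1998.

\bibitem[La]{Landi} A.~Landi, \emph{Minimal log discrepancies are lower
semicontinuous and bounded}, arXiv:2611.30971.

\bibitem[LX]{LX} C.~Li and C.~Xu, \emph{Stability of valuations and Koll\'ar
components}, J. Eur. Math. Soc. \textbf{22} (2020).

\bibitem[Liu]{Liu} J.~Liu, \emph{Lower semicontinuity of minimal log
discrepancies}, preprint, December 2026.

\bibitem[NS1]{NS1} Y.~Nakamura and K.~Shibata, \emph{Inversion of adjunction
for quotient singularities}, Algebr. Geom. \textbf{9} (2022).

\bibitem[NS2]{NS2} Y.~Nakamura and K.~Shibata, \emph{A counterexample to the
PIA conjecture for minimal log discrepancies}, Duke Math. J. \textbf{175}
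(2026).

\bibitem[NS3]{NS3} Y.~Nakamura and K.~Shibata, \emph{A characterization of
virtually free actions via arc spaces and its application to the lower
semi-continuity conjecture}, arXiv:2606.24592.

\bibitem[NS4]{NS4} Y.~Nakamura and K.~Shibata, \emph{Precise inversion of
adjunction in dimension four}, arXiv:2611.38971.

\bibitem[Po]{Po} D.~Popescu, \emph{General N\'eron desingularization and
approximation}, Nagoya Math. J. \textbf{104} (1986).

\bibitem[Re]{Re} M.~Reid, \emph{Canonical $3$-folds}, in Journ\'ees de
G\'eom\'etrie Alg\'ebrique d'Angers 1979, Sijthoff \& Noordhoff, 1980.

\bibitem[Ta]{Ta} S.~Takayama, \emph{Local simple connectedness of resolutions
of log-terminal singularities}, Internat. J. Math. \textbf{14} (2003).

\bibitem[Wu]{Wu} P.~Wu, \emph{Approximation of sections over real curves},
arXiv:2611.41331.

\bibitem[CXu]{CXu} C.~Xu, \emph{Finiteness of algebraic fundamental groups},
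Compos. Math. \textbf{150} (2014).

\bibitem[ZXu]{ZXu} Z.~Xu, \emph{Free rational curves on singular Fano
varieties}, arXiv:2611.30137.

\end{thebibliography}

\end{document}
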